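\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\ad}{ad}
\newcommand{\hgt}{\mathrm{ht}_\Gamma}
\newcommand{\cR}{\mathcal R}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\SL}{\mathbf{SL}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\pg}{\succcurlyeq}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Amplified fourth moments and the sup-norm problem]{Amplified fourth moments of eigenforms and the sup-norm problem beyond the exponent $1/4$}
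\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $L^2$-normalized holomorphic newforms of weight $m$ on a compact arithmetic hyperbolic surface attached to an Eichler order are $O(m^{1/4-\delta})$, for an absolute $\delta>0$. This follows from an amplified form of the fourth moment bound of Khayutin and Steiner. For maximal orders and generic points, we also replace their bound by an asymptotic formula with a power saving. The new ingredient is cancellation in twisted horocycle averages on a quotient of $\mathrm O(4,4)$.
\end{abstract}
\maketitle

\section{Introduction}

The sup-norm problem, initiated by Iwaniec and Sarnak \cite{IS}, asks how large a Hecke eigenform on an arithmetic surface can be at a single point. We consider holomorphic forms of large weight. Let $\cR$ be an Eichler order of level $q$ in an indefinite quaternion algebra $B$ over $\QQ$ of reduced discriminant $D_B$, and let $\Gamma$ be its group of norm one units. Let $\mathcal B_m$ be a basis of Hecke newforms of weight $m>2$ for $\Gamma$, orthonormal for the probability measure. If $B$ is split, we take $\Gamma<\SL(\ZZ)$ and put $\hgt(z)=\max_{\gamma\in\SL(\ZZ)}\Im(\gamma z)$. Otherwise, $\hgt(z)=1$. Throughout, $y=\Im z$.

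On compact sets, the Bergman kernel gives $y^{m/2}|f(z)|\ll m^{1/2}$, whereas $m^\eps$ is expected. Das--Sengupta \cite{DS} saved a small power on compact surfaces by amplification. Xia \cite{Xia} obtained $m^{1/4+\eps}$ on the modular surface from the Fourier expansion. Building on \cite{Ste}, Khayutin and Steiner \cite{KS} reached the same exponent on compact surfaces by proving
\begin{equation}\label{KSbound}
\sum_{f\in\mathcal B_m}y^{2m}|f(z)|^4\ll_\eps\covol(\Gamma)^{O(1)}m^{1+\eps}\big(1+m^{-1/2}\hgt(z)^2\big).
\end{equation}
Together with Nelson \cite{KNS}, they obtained the hybrid bound $(m\covol(\Gamma))^{1/4+\eps}$ for squarefree level. To our knowledge, $1/4$ is the best exponent available in the weight aspect, even on a fixed compact part of the modular surface; see \cite[\S1.3]{HH} for a recent account of that case. Our main result inserts an amplifier into \eqref{KSbound}. The Hecke eigenvalues are normalized so that $|\lambda_f(p)|\le2$.

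\begin{thm}\label{main}
There are absolute constants $\delta>0$ and $A\ge1$ such that, for all $z\in\mathbb H$ and all complex numbers $c_\ell$ supported on the integers $\ell\le m^\delta$ coprime to $qD_B$,
\[
\sum_{f\in\mathcal B_m}y^{2m}|f(z)|^4\Big|\sum_\ell c_\ell\lambda_f(\ell)\Big|^2\ll_\eps\big(\covol(\Gamma)\hgt(z)\big)^Am^{1+\eps}\sum_\ell|c_\ell|^2 .
\]
\end{thm}

\begin{cor}\label{sup}
There are absolute constants $\delta'>0$ and $A\geq 1$ such that every $f\in\mathcal B_m$ satisfies
\[
y^{m/2}|f(z)|\ll\big(\covol(\Gamma)\hgt(z)\big)^Am^{1/4-\delta'}.
\]
In particular, $\|y^{m/2}f\|_\infty\ll\covol(\Gamma)^Am^{1/4-\delta'}$ if $\Gamma$ is co-compact. For $\Gamma=\SL(\ZZ)$, we have $y^{m/2}|f(z)|\ll_\eps m^{1/4-\delta'}+m^{-1/4+\eps}\hgt(z)^{1/2}$.
\end{cor}

At most points, the method determines the fourth moment itself. Call $z$ \emph{$\eta$-generic} in weight $m$ if no traceless $\xi\in\cR$ with $-m^\eta\le\Nr\xi<0$ has its axis within distance $m^{\eta-1/2}$ of $z$. The excluded points cover an area $O(m^{(5\eta-1)/2})$ in any compact set.

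\begin{thm}\label{asym}
For every $0<\eta<1/5$, there is $\eta'>0$ with the following property. If $\cR$ is maximal, $m$ is even, and $z$ is $\eta$-generic, then
\[
\sum_{f\in\mathcal B_m}y^{2m}|f(z)|^4=2\dim S_m(\Gamma)+O(m^{1-\eta'}).
\]
The implied constant depends only on $\Gamma$, $\eta$, and an upper bound for $\hgt(z)$.
\end{thm}

The constant $2$ is the fourth moment of a standard complex Gaussian. Khan \cite{Kha} found it on the modular surface after averaging over both the point and the weight. Some condition on $z$ is needed: on the modular surface, all forms of weight $m\equiv2\bmod4$ vanish at $i$.

Corollary \ref{sup} remains far from the conjectured bound $m^\eps$, which we do not prove. The constant $\delta$ can be computed from the proof, but it is very small and we have not done so. Our dependence on the co-volume and the height is only polynomial, so \cite{KNS} and \eqref{KSbound} remain stronger when these are large compared with $m$.

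Section \ref{method} outlines the argument. Section \ref{theta} expresses the amplified moment as a sum over pairs of quaternions. Section \ref{horo} contains the dynamical estimate, which we apply in Section \ref{bulk}. The remaining pairs are counted in Section \ref{count}. Theorem \ref{main} and its corollary are proved in Section \ref{proofs}, and Theorem \ref{asym} in Section \ref{asymproof}.

\section{General Method}\label{method}

The proof of \eqref{KSbound} realizes the fourth moment as the norm of a theta kernel. This leads to a sum over pairs of quaternions of equal norm, at most about $m$, that move $z$ by at most about $m^{-1/2}$. Each pair carries a phase $e^{-im\theta}$, which is discarded in \cite{KS}. As explained in \cite[\S2]{KS}, the resulting count leaves no room for an amplifier. We therefore keep the phase.

The pairs are null vectors of a lattice $\Lambda$ of signature $(4,4)$. Sorting them by $\theta$ turns the sum into an integral
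\[
\int_0^\pi F(a_mk_\phi\Lambda)e^{2im\phi}\,d\phi
\]
over an expanding circle, in the manner of Eskin--Margulis--Mozes \cite{EMM}. On quotients of $\SL(\RR)$, such twisted integrals were bounded by Venkatesh \cite{Ven} and Flaminio--Forni--Tanis \cite{FFT}. Here, the circle lies in a long root $\SL$ inside $\mathrm O(4,4)$. The effective equidistribution theorems known to us, such as \cite{LMW,LMWY}, concern other embeddings, so we prove cancellation without equidistribution.

Two observations suffice. First, Ratner's shearing \cite{Rat} makes the set of lattices without cancellation very thin in the direction opposite to the horocycle. Second, the position of such a lattice transverse to $\SL$ can be recovered from two forward trajectories. Together, they force the box dimension of this set to drop each time the length of the horocycle is squared. After nine steps, the set is empty. The bookkeeping resembles the entropy argument of Margulis--Tomanov \cite{MT}, and the second observation is an elementary substitute for the projection theorems of \cite{LMW}.

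This disposes of the part of the circle that stays out of the cusp. Pairs in the cusp are orthogonal to a short null vector. Almost all of them satisfy an additional algebraic relation, which makes them sparse enough for the amplifier.

\section{The Twisted Norm of the Theta Kernel}\label{theta}

\subsection{Notation}
Put $D=qD_B$ and $\Delta=2D\,\hgt(z)$. The quantities $\Delta$ and $\covol(\Gamma)\hgt(z)$ bound each other polynomially. We assume that $m$ is even and large. Fix $g_z\in\SL(\RR)$ with $g_z.i=z$. If $\alpha\in B\otimes\RR$ and $g_z^{-1}\alpha g_z=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, set
\[
w(\alpha)=\tfrac12\big(a+d-i(b-c)\big),\qquad v(\alpha)=\tfrac12\big(a-d+i(b+c)\big).
\]
Then $\Nr\alpha=|w|^2-|v|^2$ and $\Tr\alpha=2\Re w$. For $\Nr\alpha>0$, put $\mu(\alpha)=\sqrt{\Nr\alpha}/w(\alpha)$. Let $\cR^0$ be the traceless part of $\cR$, and $\hR$ the dual of $\cR$ under $\langle\alpha,\beta\rangle=\Tr(\alpha\bar\beta)$. We have $D\hR\subset\cR$ and $D\Nr\hR\subset\ZZ$.

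In the coordinates $(w,v)$, the order $\cR$ has co-volume $D/4$, and its non-zero elements have length $\gg1/\hgt(z)$. (In a division algebra, this follows from $|\Nr\alpha|\ge1$.) Hence, all successive minima of $\cR$, $\hR$, and $\cR^0$ lie between $\Delta^{-O(1)}$ and $\Delta^{O(1)}$.

\subsection{The Theta Kernel}
For $r\in\SL(\RR)$, define
\[
\vartheta_r(\zeta)=\sum_{\alpha\in\cR,\ \Nr\alpha>0}(\Nr\alpha)^{m/2-1}\mu(\alpha r)^me(\zeta\Nr\alpha),\qquad\vartheta=\vartheta_1 .
\]
We use the following results from \cite[\S\S3.5, 4.1, 7]{KS}.
\begin{enumerate}
\item[(a)] $\vartheta_r\in S_m(\Gamma_0(D))$.
\item[(b)] For $\sigma\in\Gamma_0(D)\backslash\SL(\ZZ)$, the form $\vartheta_r|_m\sigma$ is given by the same series taken over $\hR$, with a weight $\omega_\sigma\colon\hR/\cR\to\CC$ that is independent of $r$ and bounded by $1$. For maximal $\cR$, this weight is a product over $p\mid D$ of local factors. The $p+1$ equally frequent factors at $p$ are the indicator function of $\cR_p$ and the functions $-p^{-1}e_p(t\Nr\alpha)$, $t\bmod p$, where $e_p$ is the standard character of $\QQ_p$.
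\item[(c)] Put $d_m=(m-1)\covol(\Gamma)/4\pi$. The projection of $\vartheta$ to the new space is $2d_m^{-1}\sum_{f\in\mathcal B_m}y^m|f(z)|^2f_{\rm JL}$, where $f_{\rm JL}$ is the arithmetically normalized Jacquet--Langlands transfer of $f$.
\end{enumerate}
For maximal $\cR$, the form $\vartheta$ is itself new, by the spectral expansion in \cite[\S7]{KS} and multiplicity one.

With respect to the probability measure, $\|f_{\rm JL}\|^2=\varpi_f\Gamma(m)/(4\pi)^m$, where $\varpi_f$ is the residue of $\sum\lambda_f(n)^2n^{-s}$ at $s=1$. By \cite{HL}, $\varpi_f\gg(mD)^{-\eps}$. For $(\ell,D)=1$, let $T_\ell$ be the Hecke operator with eigenvalues $\lambda_f(\ell)$, and put
\[
\cS(\ell)=\frac\pi3\,\frac{(4\pi)^{m-1}}{\Gamma(m-1)}\langle T_\ell\vartheta,\vartheta\rangle .
\]
Applying Bessel's inequality to $\sum c_\ell T_\ell\vartheta$ gives
\begin{equation}\label{bessel}
\sum_f\varpi_fy^{2m}|f(z)|^4\Big|\sum_\ell c_\ell\lambda_f(\ell)\Big|^2\le\frac{3d_m^2}{m-1}\sum_{\ell_1,\ell_2}c_{\ell_1}\overline{c_{\ell_2}}\sum_{d\mid(\ell_1,\ell_2)}\cS\Big(\frac{\ell_1\ell_2}{d^2}\Big).
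\end{equation}
For maximal $\cR$, we have the identity
\begin{equation}\label{exact}
\sum_f\varpi_f\lambda_f(\ell)y^{2m}|f(z)|^4=\frac{3d_m^2}{m-1}\cS(\ell).
\end{equation}

\subsection{The Geometric Expansion}
Let $\gamma$ run over representatives of the at most $\ell^2$ classes in $\Gamma\backslash\{\gamma\in\cR:\Nr\gamma=\ell\}$. If $\alpha\in\hR$ has norm $n\ell$ with $n\in D^{-1}\mathbb N$, then
\begin{equation}\label{mult}
\#\{\gamma:\alpha\in\hR\gamma\}=\sum_{d\mid(\ell,Dn),\ \alpha\in d\hR}d .
\end{equation}
This is the usual local count of sublattices of index $\ell$ containing a given lattice of rank two. Comparing Fourier coefficients, we obtain $T_\ell\vartheta=\ell^{-1/2}\sum_\gamma\vartheta_{\gamma/\sqrt\ell}$.

\begin{lem}\label{geom}
Write $\mathbb E_\sigma$ for the average over $\Gamma_0(D)\backslash\SL(\ZZ)$. Then $\cS(\ell)=\ell^{-1/2}\,\mathbb E_\sigma\sum_\gamma S_{\sigma,\gamma}$, where
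\[
S_{\sigma,\gamma}=\sum_{\substack{\alpha\in\hR\gamma,\ \beta\in\hR\\ \Nr\alpha/\ell=\Nr\beta=n>0}}\omega_\sigma(\alpha\gamma^{-1})\overline{\omega_\sigma(\beta)}\,\frac{W(n/m)}n\,\mu(\alpha)^m\overline{\mu(\beta)}^m .
\]
Uniformly in $m$, the function $W$ satisfies $|W(x)|+|xW'(x)|\ll_j(1+x)^{-j}$ for all $j$, and $W(x)=1+O(x)$. Moreover, $\int_0^\infty W(x)\,dx=(m-1)/12m$.
\end{lem}

\begin{proof}
We use a device from the computation of Petersson norms \cite{Nel,Col}. Put $\psi(t)=\sum_{k\ne0}(2\pi k^2/t-1)e^{-\pi k^2/t}$. This function decays rapidly at $0$, and by Poisson summation it tends rapidly to $1$ at infinity. The same holds for $t\psi'(t)$, with limit $0$.

The series $\Theta(t)=\sum_{c,d\in\ZZ}\exp(-\pi t|c\zeta+d|^2/\Im\zeta)$ satisfies $t\Theta(t)=\Theta(1/t)$. Thus $\Theta(1)+2\Theta'(1)=0$, which says that the incomplete Eisenstein series of level one attached to $\psi$ equals $1$. In particular, $\int\psi(t)t^{-2}dt=\pi/3$.

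Multiply the $\SL(\ZZ)$-invariant function $(\Im\zeta)^m\,\mathbb E_\sigma(T_\ell\vartheta|_m\sigma)\overline{(\vartheta|_m\sigma)}$ by this series, integrate, and unfold. By (b), we obtain the formula with
\[
W(x)=\frac1{\Gamma(m-1)}\int_0^\infty\psi\Big(\frac t{4\pi mx}\Big)t^{m-2}e^{-t}\,dt .
\]
The properties of $W$ follow from those of $\psi$.
\end{proof}

\section{Twisted Horocycle Averages}\label{horo}

In this section, $K\ge2$ is an arbitrary parameter, and $x\pl x'$ means $x\le K^{O(1)}x'$ with an absolute exponent.

Let $V=V_+\oplus V_0\oplus V_-=\CC\oplus\CC^2\oplus\CC\simeq\RR^8$, with its Euclidean norm and the quadratic form
\[
Q(X)=\Im(\overline{X_+}X_-)-|v_1|^2+|v_2|^2,\qquad X_0=(v_1,v_2).
\]
Put $G=\mathrm O(Q)$ and $P=V_+\oplus V_-$. For $g\in G$, we write $g_{ij}\colon V_j\to V_i$ for its blocks. The group $H=\SL(\RR)$ embeds in $G$ by acting on the column $(X_+,X_-)$. Set
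\[
a_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\quad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad k_\phi=\begin{pmatrix}\cos\phi&\sin\phi\\-\sin\phi&\cos\phi\end{pmatrix}.
\]
As $\mathfrak{so}(P)\simeq\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, we have $\mathfrak g=\mathfrak h\oplus\mathfrak c\oplus\mathfrak v$. Here, $\mathfrak c$ centralizes $H$, and $\mathfrak v$ consists of the elements that map $P$ to $V_0$ and $V_0$ to $P$.

A \emph{marked lattice} is a lattice $\Lambda\subset V$ with $DQ(\Lambda)\subset\ZZ$, together with a function $\omega\colon\Lambda/D\Lambda\to\CC$. The group $G$ acts on marked lattices. We call $\Lambda$ \emph{$K$-bounded} if it has a basis matrix $b$ with $\|b^{\pm1}\|\le K$.

\begin{lem}\label{nondiv}
Let $\Lambda$ be $K$-bounded and $T\ge1$. Then $a_Tu_s\Lambda$ is $K^{O(1)}$-bounded for all $s\in[0,1]$ outside a set of measure $1/4K$. The same holds for $a_Tk_\phi\Lambda$, $\phi\in[0,\pi]$.
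\end{lem}

\begin{proof}
In an irreducible representation of $H$, the highest weight coordinate of $u_sY$ is a polynomial in $s$ whose coefficients determine $Y$. Hence $\sup_{s\in[0,1]}\|a_Tu_sY\|\gg\|Y\|$ for all $Y\in\bigwedge^jV$. So every sublattice of $a_Tu_s\Lambda$ has co-volume $\gg K^{-8}$ for some $s$. By quantitative non-divergence \cite[Theorem 5.2]{KM}, the set of $s$ for which $a_Tu_s\Lambda$ has a non-zero vector shorter than $\lambda$ has measure $\ll(K^8\lambda)^c$, with $c>0$ absolute. Reduction theory gives the first claim. For the second, note that $k_\phi u_{-\tan\phi}$ is bounded and lower triangular for $0\le\phi\le\pi/4$, and cover $[0,\pi]$ by four such arcs.
\end{proof}

\begin{thm}\label{dyn}
There is an absolute constant $C_0$ with the following property. Let $D\le K$, and let $\Lambda_0$ be a $K$-bounded marked lattice. Let $F$ be a function on $G\Lambda_0$ with $|F|\le1$ and $|F(g\Lambda)-F(\Lambda)|\le K\|g-1\|$ for all $g$ and $\Lambda$. Put
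\[
I_T(\Lambda)=\int_0^1F(a_Tu_s\Lambda)e^{2iTs}\,ds .
\]
Then $|I_T(\Lambda_0)|<1/K$ for all $T\ge K^{C_0}$.
\end{thm}

\begin{proof}
Suppose that $|I_{T_9}(\Lambda_0)|\ge1/K$, where $T_9$ exceeds a sufficiently large power of $K$. Put $K_9=K$. For $0\le j\le8$, put $T_j=T_{j+1}^{1/2}$ and $K_j=K_{j+1}^{C_1}$, with $C_1$ a large absolute constant.

Let $\cY_j$ be the set of pairs $(\Lambda,b)$, where $\Lambda\in G\Lambda_0$ satisfies $|I_{T_j}(\Lambda)|\ge1/K_j$ and $b$ is a basis of $\Lambda$ with $\|b^{\pm1}\|\le K_j$. Let $\cM_j$ be the number of balls of radius $T_j^{-1/2}$ needed to cover $\{b^{-1}P:(\Lambda,b)\in\cY_j\}$ in the Grassmannian of $4$-spaces in $\RR^8$. This manifold has dimension $16$, so $\cM_0\ll T_0^8$. We claim that
\begin{equation}\label{rec}
\cM_{j+1}\pl T_j^{-2}\cM_j^2 .
\end{equation}
By induction, this gives $\cM_j\pl T_j^{8-j}$. Thus $\cM_9\pl T_9^{-1}$, contradicting $\cM_9\ge1$.

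Fix $j$ and write $T=T_j$. Since $a_Tu_{s'}a_Tu_s=a_{T^2}u_{s+s'/T}$, we have
\[
I_{T^2}(\Lambda)=\int_0^1I_T(a_Tu_s\Lambda)e^{2iT^2s}\,ds+O(1/T).
\]
By Lemma \ref{nondiv}, for each $(\Lambda,b)\in\cY_{j+1}$ there is therefore a set $\Sigma(\Lambda)\subset[0,1]$ of measure at least $1/4K_{j+1}$ such that $a_Tu_s\Lambda$, with a suitable basis, belongs to $\cY_j$ for all $s\in\Sigma(\Lambda)$.

\smallskip\noindent\emph{Step 1: shearing.}
We split $\cY_j$ into $\pl\cM_j$ classes such that, for two members of one class, $g=b'b^{-1}$ satisfies
\begin{equation}\label{blocks}
\|g^{\pm1}\|\ll1,\qquad\|g_{0\pm}\|,\|g_{\pm0}\|\ll T^{-1/2},\qquad\|g_{-+}\|\pl T^{-1}.
\end{equation}
The Gram matrix of $b$ under $Q$ and the function $\omega\circ b$ on $(\ZZ/D\ZZ)^8$ take $\pl1$ values. If they agree for $b$ and $b'$, then $g\in G$ and $\Lambda'=g\Lambda$ as marked lattices. Let $\eta=K_j^{-10}$ and assume, as we may, that $K_j$ is large. Sorting further by the approximate positions of $b$ and $b^{-1}P$, we obtain $\pl\cM_j$ parts within which $\|g-1\|\le\eta$ and $\operatorname{dist}(gP,P)\le\eta T^{-1/2}$.

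Fix a member $(\Lambda,b)$ of one part. Every other member is $(g\Lambda,gb)$ with
\[
g=\exp(Y)hc,\qquad Y\in\mathfrak v,\quad h=\begin{pmatrix}h_1&h_2\\h_3&h_4\end{pmatrix}\in H,\quad c\in\exp\mathfrak c,
\]
where each factor is $1+O(\eta)$. Since $gP=\exp(Y)P$, we have $\|Y\|\ll\eta T^{-1/2}$. Write $u_sh=p_su_{s^*}$, with $p_s=1+O(\eta)$ lower triangular. Then
\[
s=\psi_h(s^*)=\frac{h_1s^*-h_2}{h_4-h_3s^*},\qquad a_Tu_sg=\exp\big(\mathrm{Ad}(a_Tu_s)Y\big)\,c\,(a_Tp_sa_T^{-1})\,a_Tu_{s^*}.
\]
The first three factors on the right are $1+O(\eta)$, because $\mathrm{Ad}(a_Tu_s)$ has norm $\ll T^{1/2}$ on $\mathfrak v$. Changing variables in $I_T(g\Lambda)$ gives
\begin{equation}\label{chirp}
\Big|\int_0^1F(a_Tu_s\Lambda)e^{2iT\psi_h(s)}\,ds\Big|\ge\frac1{2K_j}.
\end{equation}

For two such matrices, put $d(h,h')=|h_3-h_3'|+|h_4-h_4'|$. As $\psi_h'(s)=(h_4-h_3s)^{-2}$, we have
\[
|\psi_h'(s)-\psi_{h'}'(s)|\asymp|h_4-h_4'-(h_3-h_3')s| .
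\]
This is at most $\lambda$ on a set of measure $\ll\lambda/d(h,h')$. On the complement, we use the first derivative test. Optimizing $\lambda$ yields
\[
\int_0^1e^{2iT(\psi_h(s)-\psi_{h'}(s))}ds\ll\big(Td(h,h')\big)^{-1/2}.
\]
Suppose that $J$ members have mutual distances at least $K_j^5/T$. Summing \eqref{chirp} and applying Cauchy--Schwarz gives $J^2/4K_j^2\le J+J^2/8K_j^2$, so $J\le8K_j^2$. Hence, the part splits into $\pl1$ classes within which $d(h,h')\pl1/T$.

Two members of a class differ by $\exp(Y')h'h^{-1}c'c^{-1}\exp(-Y)$. The lower left entry of $h'h^{-1}$ is $\pl1/T$, and $c'c^{-1}$ preserves $V_+$, $V_0$, and $V_-$. The terms of first order in $Y$ and $Y'$ do not contribute to the blocks from $P$ to $P$. This proves \eqref{blocks}.

\smallskip\noindent\emph{Step 2: transport.}
We show that the planes
\begin{equation}\label{planes}
b^{-1}u_{-s}V_-,\qquad(\Lambda,b)\in\cY_{j+1},\quad s\in\Sigma(\Lambda),
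\end{equation}
can be covered by $\pl\cM_j$ balls of radius $1/T$.

For each triple $(\Lambda,b,s)$, choose $\gamma\in\mathbf{GL}_8(\ZZ)$ such that $(a_Tu_s\Lambda,a_Tu_sb\gamma)\in\cY_j$. Take two triples whose images lie in the same class, and let $g$ be the quotient of the two new bases. Then
\[
g^*:=a_T^{-1}ga_T=u_{s'}b'\gamma'\gamma^{-1}b^{-1}u_{-s}.
\]
By \eqref{blocks}, we have $\|g^*\|\pl1$ and $\|g^*_{+-}\|,\|g^*_{0-}\|\ll1/T$. As $g^*\in G$, also $\|(g^*)^{-1}\|\pl1$. It follows that $\|\gamma'\gamma^{-1}\|\pl1$, so only $\pl1$ matrices $\gamma$ occur in each class. When $\gamma=\gamma'$, we have $b^{-1}u_{-s}V_-=b'^{-1}u_{-s'}g^*V_-$. Since $g^*V_-$ lies within $\pl1/T$ of $V_-$, the two planes \eqref{planes} lie within $\pl1/T$ of each other. The claim follows.

\smallskip\noindent\emph{Step 3: two trajectories.}
Choose at least $\cM_{j+1}$ members of $\cY_{j+1}$ whose spaces $b^{-1}P$ are $1/T$-separated. For each of them, choose a maximal $1/T$-separated subset of $\Sigma(\Lambda)$. It contains $\pg T^2$ pairs $(s,s')$ with $|s-s'|\pg1$. To each such quadruple $(\Lambda,b,s,s')$, assign two balls from Step 2 containing $b^{-1}u_{-s}V_-$ and $b^{-1}u_{-s'}V_-$.

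These two planes span $b^{-1}P$, and their principal angles are $\pg1$. So the balls determine $b^{-1}P$ up to a distance $\pl1/T$, which leaves $\pl1$ choices for $(\Lambda,b)$. They then determine $s$ and $s'$ up to $\pl1/T$, which again leaves $\pl1$ choices. Therefore $\cM_{j+1}T^2\pl\cM_j^2$, which is \eqref{rec}.
\end{proof}

\section{Reduction to the Cusp}\label{bulk}

From now on, $K=m^\kappa$, and we assume $\Delta,\ell\le K$ and $0<\eps<\kappa$. Put
\[
\rho_1=K^{-C},\qquad\rho_{j+1}=\rho_j^{100}.
\]
We first choose the absolute constant $C$ large, and then $\kappa$ sufficiently small. The exponents implied by $\pl$ depend on neither. The weight is large in terms of $\eps$.

Identify $(x_1,x_2)\in(B\otimes\RR)^2$, with coordinates $(w_i,v_i)$, with the vector $X\in V$ given by
\[
X_+=w_1-w_2,\qquad X_-=i(w_1+w_2),\qquad X_0=(v_1,v_2).
\]
Then $Q(X)=\Nr x_1-\Nr x_2$, and $k_\phi$ sends $(w_1,w_2)$ to $(e^{i\phi}w_1,e^{-i\phi}w_2)$. Fix $\sigma$ and $\gamma$. The lattice
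\[
\Lambda=\{(\alpha/\sqrt\ell,\beta):\alpha\in\hR\gamma,\ \beta\in\hR\},
\]
marked by $\omega=\omega_\sigma(\alpha\gamma^{-1})\overline{\omega_\sigma(\beta)}$, is $K^{O(1)}$-bounded. We also denote its vectors by $(\alpha,\beta)$, and we write $\sys$ for the length of a shortest non-zero vector. Put
\[
\|X\|_\phi^2=\|a_mk_\phi X\|^2=m|e^{i\phi}w_1-e^{-i\phi}w_2|^2+m^{-1}|e^{i\phi}w_1+e^{-i\phi}w_2|^2+|v_1|^2+|v_2|^2 .
\]

A null vector $X$ with $n=\Nr x_2>0$ is \emph{admissible} if $n\le m^{1+\eps}$ and $|v_i|^2\le m^{\eps-1}n$ for $i=1,2$. Its angle is $\phi_X=-\frac12\arg(w_1/w_2)\in\RR/\pi\ZZ$. For $|\phi-\phi_X|\le1/m$, we have
\begin{equation}\label{size}
\|X\|_\phi\ll m^\eps\sqrt{n/m}\pl1 .
\end{equation}
An admissible $X\in\Lambda$ is \emph{cuspidal} if $\sys(a_mk_\phi\Lambda)\le\rho_5$ for all these $\phi$. It is \emph{diagonal} if $\alpha=\pm\sqrt\ell\beta$.

Fix a smooth $\chi_0\colon\RR\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For null vectors, put $\Psi(X)=0$ if $n\le0$, and otherwise
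\[
\Psi(X)=\frac{W(n/m)}n\,\mu(x_1)^m\overline{\mu(x_2)}^m\,\chi_0\Big(\frac n{m^{1+\eps}}\Big)\prod_{i=1,2}\chi_0\Big(\frac{|v_i|^2}{m^{\eps-1}n}\Big).
\]
This is supported on admissible vectors and is $O(1/n)$.

\begin{prop}\label{reduce}
There are weights $0\le\nu(X)\le1$, equal to $0$ unless $X$ is cuspidal and equal to $1$ for diagonal $X$, such that
\[
S_{\sigma,\gamma}=\sum_{X\in\Lambda\text{ admissible}}\nu(X)\omega(X)\Psi(X)+O(K^{-3}).
\]
\end{prop}

\begin{proof}
Since $|\mu(x_i)|^m=(1+|v_i|^2/n)^{-m/2}$ and $W$ decays rapidly, trivial lattice point bounds give $S_{\sigma,\gamma}=\sum\omega(X)\Psi(X)+O(1/m)$.

Let $\varkappa\ge0$ be smooth and even, supported in $[-1,1]$, with integral $1$. Define $\Phi$ on the null cone by $\Phi(a_mX)=m\varkappa(m\phi_X)\Psi(X)$, taking $|\phi_X|\le\pi/2$. Since $\Psi(k_\phi X)=e^{-2im\phi}\Psi(X)$, we have
\[
\Phi(a_mk_\phi X)e^{2im\phi}=m\varkappa\big(m(\phi-\phi_X)\big)\Psi(X).
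\]
For a marked lattice $\Lambda'\in G\Lambda$, put
\[
\chi(\Lambda')=\chi_0\Big(\frac{\sys\Lambda'}{2\rho_6}\Big),\qquad F(\Lambda')=\big(1-\chi(\Lambda')\big)\sum_{Y\in\Lambda',\ Q(Y)=0}\omega(Y)\Phi(Y).
\]
Set $\nu(X)=m\int\varkappa(m(\phi-\phi_X))\chi(a_mk_\phi\Lambda)\,d\phi$. Then
\begin{equation}\label{circle}
\sum_X(1-\nu(X))\omega(X)\Psi(X)=\int_{\RR/\pi\ZZ}F(a_mk_\phi\Lambda)e^{2im\phi}\,d\phi .
\end{equation}
As $a_mk_\phi a_m^{-1}$ is bounded for $\phi\ll1/m$, the weight $\nu$ is supported on cuspidal vectors. If $X$ is diagonal, then $\ell$ is a square. In that case, one of the vectors $(\pm\ell,\sqrt\ell)\in\Lambda$ has length $\pl m^{-1/2}$ for $|\phi-\phi_X|\le1/m$, so $\nu(X)=1$.

It remains to bound \eqref{circle}. On the support of $\Phi$, the vector $Y=a_mX$ satisfies $|Y_-|\asymp\sqrt{n/m}$ and $\|Y\|\ll m^\eps|Y_-|\pl1$. Moreover,
\[
m\phi_X=-m\Re\arctan\frac{Y_+}{mY_-},\qquad\frac nm=\frac14\Big|Y_--\frac{iY_+}m\Big|^2-\frac{|v_2|^2}m .
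\]
So $\Phi$ and its first derivatives are $\le(K/\rho_6)^{O(1)}$ on $\|Y\|\ge\rho_6/2$. The same bound follows for $F$ and its Lipschitz constant.

Put $T=\sqrt m$. For $0\le s\le1$, we have $a_mk_{s/T}=(1+O(1/T))\,a_Tu_sa_T$. Shift $\phi$ by $s/T$ in \eqref{circle} and average over $s$. This gives
\[
\int_0^\pi I_T(a_Tk_\phi\Lambda)e^{2im\phi}\,d\phi+O\big((K/\rho_6)^{O(1)}/T\big).
\]
Normalize $F$, and apply Lemma \ref{nondiv} and Theorem \ref{dyn} with small absolute powers of $m$ as their parameters. We find that \eqref{circle} is $\ll(K/\rho_6)^{O(1)}m^{-c}$ for an absolute $c>0$. This is $O(K^{-3})$ if $\kappa$ is small enough.
\end{proof}

\section{Counting Pairs of Quaternions in the Cusp}\label{count}

We use two standard facts. First, dilating a symmetric convex body of dimension $k$ by $M\ge1$ multiplies its number of lattice points by $O(M^k)$. Second, a non-degenerate integral binary form represents a given non-zero integer $O(m^\eps)$ times, provided that the coefficients and variables are of size $m^{O(1)}$. We call the latter the divisor bound.

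\subsection{Traceless Parts}
For $(\alpha,\beta)\in\Lambda$, write
\[
2D\alpha=t_1+\xi_1,\qquad2D\beta=t_2+\xi_2,\qquad t_i\in\ZZ,\quad\xi_i\in\cR^0 .
\]
The pair is \emph{resonant} if $t_1^2=\ell t_2^2$. For traceless $\xi$, put $x(\xi)=\Im w(\xi)$, so that $\Nr\xi=x^2-|v|^2$.

Let $\tau_1\le\tau_2\le\tau_3$ be the successive minima of $\cR^0$ for the norm $|\xi|_*=\max(|x|/\sqrt m,|v|)$. By Minkowski's theorem, $m^{-1/2}\pl\tau_1\tau_2\tau_3\pl m^{-1/2}$. Let $\xi_0$ attain $\tau_1\pl m^{-1/6}$. Since $|v(\xi_0)|$ is tiny, $\Nr\xi_0>0$. Thus $E=\QQ(\xi_0)$ is an imaginary quadratic field, and $\Nr$ is negative definite on $E^\perp$. In particular, $\Nr$ is non-degenerate on every subspace containing $E$.

Let $\cT(Z,\rho)$ be the number of $\xi\in\cR^0$ with $|x|\le Z$ and $|v|\le\rho$.

\begin{lem}\label{basic}
Let $1\pl Z\le m$ and $\rho\pl1$.
\begin{enumerate}
\item $\cT(Z,\rho)\pl Z$. If $r\in\{2,3\}$ and $\tau_r\pl\rho$, then $\cT(Z,\rho)\pl(Z+\tau_r\sqrt m)\rho^{r-1}$.
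\item The number of null vectors in $\Lambda$ with $|w_i|\le Z$ and $|v_i|\le\rho$ is $\pl Z\cT(Z,\rho)$. The number of non-resonant ones is $\pl\cT(Z,\rho)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first bound is trivial. For the second, take vectors attaining $\tau_1,\dots,\tau_r$. If $r=2$, add an independent vector of Euclidean length $\pl1$. The parallelepiped they span contains a fundamental domain for $\cR^0$. Its sum with the cylinder $|x|\le Z$, $|v|\le\rho$ has volume $\pl(Z+\tau_r\sqrt m)\rho^{r-1}$.

(2) The null condition reads $t_1^2-\ell t_2^2=\ell\Nr\xi_2-\Nr\xi_1$. For non-resonant vectors, choose $\xi_1,\xi_2$ and apply the divisor bound. For resonant ones, choose $t_2$ and $\xi_2$. Then $t_1$ is determined up to sign, and $|x(\xi_1)|$ lies within $\pl1$ of $\sqrt\ell|x(\xi_2)|$. This leaves $\pl1$ choices.
\end{proof}

Call an admissible pair \emph{short} if $n\le m\rho_1^2$, and \emph{long} otherwise.

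\begin{lem}\label{short}
The sum of $1/n$ over the short pairs $(\alpha,\beta)\notin E^2$ is $\pl\rho_1$.
\end{lem}

\begin{proof}
If there is such a pair with $n\asymp m\rho^2$, then $\tau_2\pl\rho$. By Lemma \ref{basic}, there are then $\pl m\rho^3$ pairs in this range. Sum over dyadic $\rho\le\rho_1$.
\end{proof}

\subsection{Non-special Pairs}
Since $DQ(\Lambda)\subset\ZZ$, the vectors $Y\in\Lambda$ with $\|Y\|_\phi\le2\rho_1$ are null, mutually orthogonal, and orthogonal to every $X\in\Lambda$ satisfying \eqref{size}. Let $N_\phi(\rho)$ be the number of non-zero $Y\in\Lambda$ with $\|Y\|_\phi\le\rho$, and let $N'_\phi(\rho)$ count the non-resonant ones.

\begin{lem}\label{integrals}
Let $\rho_5\le\rho\le\rho_1$, $r\in\{1,2,3\}$, and $\tau_r\pl\rho^2$. Then $\int_0^\pi N_\phi(\rho)\,d\phi\pl\rho^{r+1}$. If $r\ge2$, then also $\int_0^\pi N'_\phi(\rho)\,d\phi\pl\rho^{r+2}$.
\end{lem}

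\begin{proof}
A contributing vector has $|v_i|\le\rho$ and $1\pl Z\le\rho\sqrt m$, where $Z=\max|w_i|$. It is counted for a set of $\phi$ of measure $\ll\rho/(Z\sqrt m)$. We split $Z$ dyadically and use Lemma \ref{basic}.

The first integral is $\pl\rho m^{-1/2}\cT(\rho\sqrt m,\rho)\pl\rho^{r+1}$. The second is $\pl\max_Z\rho\,\cT(Z,\rho)^2/(Z\sqrt m)$. For $Z\le\rho^2\sqrt m$, we use $\cT^2\pl Z\cdot\rho^{r+1}\sqrt m$ and get $\rho^{r+2}$. For larger $Z$, we use $\cT\pl Z\rho^{r-1}$ and get $\rho^{2r}\le\rho^{r+2}$.
\end{proof}

Write $\alpha_E$ for the orthogonal projection of $\alpha$ to $E$. A pair is \emph{special} if it is resonant or if $\Nr\alpha_E=\ell\Nr\beta_E$.

\begin{prop}\label{nonspecial}
The number of cuspidal pairs that are not special is $\pl m\rho_1^{42}$.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the set of $\phi$ with $\sys(a_mk_\phi\Lambda)\le\rho_5$. By \eqref{size}, it suffices to show that the number of non-special $X\in\Lambda$ with $\|X\|_\phi\pl1$, integrated over $\mathcal E$, is $\pl\rho_1^{42}$.

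Fix $\phi\in\mathcal E$. Let $U_j$ be the rational span of the vectors with $\|Y\|_\phi\le\rho_j$. The spaces $U_1\supset\dots\supset U_5\ne0$ are totally isotropic, so they have dimension at most $4$. Hence $U_j=U_{j+1}=:U$ for some $j\le4$. Put $k=\dim U$ and $\rho=\rho_j^{50}$, so that $\rho^2=\rho_{j+1}$. Dilating first inside $U$ and then in $V$, we get
\begin{equation}\label{dilate}
\#\{X\in\Lambda:\|X\|_\phi\pl1\}\pl\rho_j^{-8}\rho^{-k}N_\phi(\rho).
\end{equation}

Let $\Pi\subset B$ be the smallest subspace with $E\subset\Pi$ and $U\subset\Pi^2$, and put $r=\dim\Pi-1$. The traceless part of $\Pi$ is spanned by elements of $\cR^0$ with $|\xi|_*\pl\rho^2$, so $\tau_r\pl\rho^2$. As $\Pi^2$ is non-degenerate, $k\le r+1$. We split $\mathcal E$ according to $(j,k,r)$ and the following cases.

\emph{Case I: $k\le r$.} By Lemma \ref{integrals}, the integral of \eqref{dilate} is $\pl\rho_j^{-8}\rho=\rho_j^{42}$.

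\emph{Case II: $k=r+1\ge3$, and $U$ contains a non-resonant vector.} The quadratic form $t_1^2-\ell t_2^2$ is non-zero on $U$. So it is non-zero at some $Y_0\in\Lambda$ with $\|Y_0\|_\phi\le2\rho^2$. For every $Y$, one of $Y$ and $Y\pm Y_0$ is then non-resonant. Thus $N_\phi(\rho)\le3N'_\phi(2\rho)$, and Lemma \ref{integrals} again gives $\rho_j^{42}$.

\emph{Case III: the remaining $\phi$.} Now $k=r+1$, so $U$ is its own orthogonal complement in $\Pi^2$. Every $X$ under consideration is orthogonal to $U$, so its projection to $\Pi^2$ lies in $U$. If $r=1$, then $\Pi=E$ and this projection is null, so $X$ is special. If $r\ge2$, the projection is resonant. Since projecting to $\Pi$ preserves traces, $X$ is resonant as well.
\end{proof}

\subsection{Special Pairs}
Here, we cannot afford to lose powers of $\ell$.

\begin{lem}\label{partners}
Suppose that $\Nr\xi_2\ge\sqrt m$. Then $\beta$ occurs in special admissible pairs with only $m^{O(\eps)}$ elements $\alpha\in\hR$. For pairs with $\Nr\alpha_E=\ell\Nr\beta_E$, the assumption on $\xi_2$ is unnecessary.
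\end{lem}

\begin{proof}
If $\Nr\alpha_E=\ell\Nr\beta_E$, then the components of $\alpha$ in the definite planes $E$ and $E^\perp$ have prescribed norms. Their denominators are $m^{O(1)}$, so the divisor bound applies.

If the pair is resonant, then $|t_1|$ and $\Nr\xi_1\ge\sqrt m$ are prescribed, and $|v(\xi_1)|\pl1$. Fix the sign of $x(\xi_1)$. Differences of the possible $\xi_1$ then satisfy $|x|\pl m^{-1/4}$ and $|v|\pl1$. Any three of them have determinant $\pl m^{-1/4}$, so they are linearly dependent. On their span, which has dimension at most $2$, we have $|x|\pl m^{-1/4}|v|$. So $\Nr$ is negative definite there. The component of $\xi_1$ orthogonal to this span is fixed, and therefore the component inside it has a prescribed norm. The divisor bound applies again.
\end{proof}

\begin{lem}\label{divis}
Let $m^{9/10}\le N\le m^{1+\eps}$ and $d\le K$. The number of $\beta\in\hR$ with $0<\Nr\beta\le N$, $|v(\beta)|^2\le m^{\eps-1}\Nr\beta$, and $d\mid D\Nr\beta$ is $\ll\Delta^{O(1)}m^{O(\eps)}N/d$.
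\end{lem}

\begin{proof}
Put $Z=4Dm^\eps\sqrt N$ and $\rho=Z/\sqrt m\ll Dm^{2\eps}$. It suffices to count $(t,\xi)$ with $|t|\le Z$, $|\xi|_*\le\rho$, and $d\mid t^2+\Nr\xi$. Since $d\tau_1\le\rho$, we may replace $\xi$ by $\xi+k\xi_0$ and average over $1\le k\le d$, at the cost of doubling $\rho$.

Put $p_\xi(k)=\Nr(\xi+k\xi_0)$ and $h(\xi)=\gcd(d,\Nr\xi_0,\langle\xi,\xi_0\rangle)$. The congruence $t^2\equiv-p_\xi(k)\bmod d$ has $\ll d^\eps e$ solutions, where $e^2$ is the largest square dividing $(d,p_\xi(k))$. A polynomial of degree at most two with content coprime to $M$ has $O(M^{1/2+\eps})$ roots modulo $M$. So for $e^2\mid d$, the proportion of $k$ with $e^2\mid p_\xi(k)$ is $\ll d^\eps h(\xi)^{1/2}/e$. Our count is therefore
\[
\ll m^{O(\eps)}\frac Zd\sum_{h\mid(d,\Nr\xi_0)}h^{1/2}\,\#\{\xi\in\cR^0:|\xi|_*\le2\rho,\ h\mid\langle\xi,\xi_0\rangle\}.
\]

The elements of the last set generate a lattice $L$ that contains $\xi_0$ as a primitive vector. Its Gram determinant under $\langle\,,\rangle$ is non-zero. It is also divisible by $h$, because the row of $\xi_0$ is. Hence $L$ has Euclidean co-volume $\gg h^{1/2}$ in its span. The section of the cylinder $|\xi|_*\le2\rho$ by this span has volume $\ll Z(1+\rho)^2$, and it is spanned by its lattice points. So it contains $\ll Z(1+\rho)^2h^{-1/2}$ points of $L$. The lemma follows.
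\end{proof}

\section{Proof of Main Theorem}\label{proofs}

\begin{prop}\label{twisted}
If $\Delta,\ell\le K$ and $(\ell,D)=1$, then $\cS(\ell)\ll_\eps\Delta^{O(1)}m^\eps\ell^{-1/2}$.
\end{prop}

\begin{proof}
By Lemma \ref{geom} and Proposition \ref{reduce}, we must bound the sum of $1/n$ over all $\gamma$ and all cuspidal pairs by $\Delta^{O(1)}m^{O(\eps)}$.

For each $\gamma$, Lemma \ref{short} and Proposition \ref{nonspecial} show that the short pairs outside $E^2$ and the long non-special pairs contribute $\pl\rho_1$. There are $\pl m^{3/4}$ resonant pairs with $\Nr\xi_2<\sqrt m$, by the proof of Lemma \ref{basic}(2), so the long ones among them also contribute $\pl\rho_1$. If $C$ is large, all these terms are $O(1)$ after summing over $\gamma$.

The remaining pairs are covered by Lemma \ref{partners}. By \eqref{mult}, they contribute
\[
\ll m^{O(\eps)}\sum_{d\mid\ell}d\sum_{\beta:\ d\mid D\Nr\beta}\frac1{\Nr\beta},
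\]
where $\beta$ either lies in $E$ or belongs to a long pair. The inner sum is $\ll\Delta^{O(1)}m^{O(\eps)}/d$, by the divisor bound in the first case and by Lemma \ref{divis} in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta=\kappa/2$. If $\Delta>K$, or if $m$ is bounded in terms of $\eps$, the claim follows from \eqref{KSbound} and a trivial bound for the amplifier, after enlarging $A$. Otherwise, \eqref{bessel} and Proposition \ref{twisted} bound the left-hand side by $\Delta^{O(1)}m^{1+\eps}$ times
\[
\sum_d\Big(\sum_k\frac{|c_{dk}|}{\sqrt k}\Big)^2\ll\log m\sum_{d,k}|c_{dk}|^2\ll m^\eps\sum_\ell|c_\ell|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{sup}]
We may assume that $m$ is large and $D\le m$. Following \cite{IS}, take $c_\ell=\lambda_f(\ell)$ for $\ell\in\{p,p^2\}$, where $p\le m^{\delta/2}$ and $p\nmid D$. Since $\lambda_f(p)^2-\lambda_f(p^2)=1$, we have $\sum|c_\ell|^2\gg m^{\delta/2}/\log m$. Keeping only $f$ in Theorem \ref{main} gives the first claim for any $\delta'<\delta/8$.

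For $\SL(\ZZ)$, let $z$ lie in the standard fundamental domain. As in \cite{Xia}, the Fourier expansion and Deligne's bound give
\[
y^{m/2}|f(z)|\ll m^\eps\sum_{n\geq1}n^{-1/2+\eps}\frac{(4\pi ny)^{m/2}e^{-2\pi ny}}{\Gamma(m)^{1/2}}\ll m^{2\eps}\big(m^{1/4}y^{-1/2}+m^{-1/4}y^{1/2}\big).
\]
Use this for $y\ge m^{\delta'/2A}$ and the first claim for smaller $y$, and then decrease $\delta'$.
\end{proof}

\section{Proof of the Asymptotic Formula}\label{asymproof}

Assume the hypotheses of Theorem \ref{asym}, with $m$ large. Suppose that $\tau_3>m^{-\eta/3}$. By transference, $\cR^0$ then contains some $\xi\ne0$ with $|v|\ll m^{\eta/3}$ and $|x|\ll m^{\eta/3-1/2}$. Thus $-m^\eta\le\Nr\xi<0$. The distance from $z$ to the axis of $\xi$ is $\operatorname{arsinh}(|x|/|\Nr\xi|^{1/2})\le|x|$, contrary to genericity. After decreasing $\kappa$ in terms of $\eta$, we therefore have $\tau_3\le\rho_6$.

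\subsection{Non-diagonal Pairs}
\begin{lem}\label{offdiag}
The sum of $1/n$ over the short pairs outside $\QQ^2$ and the long cuspidal non-diagonal pairs is $\pl\rho_1$.
\end{lem}

\begin{proof}
If there is a short pair outside $\QQ^2$ with $n\asymp m\rho^2$, then $\tau_1\pl\rho$. Hence $\cT(\rho\sqrt m,\rho)\ll\prod(1+\rho/\tau_i)\pl\rho\sqrt m\,\rho_1^2$. Lemma \ref{basic}(2) now handles the short pairs.

For the long pairs, it suffices to bound their number by $\pl m\rho_1^3$. Call a pair \emph{antidiagonal} if $\alpha=\pm\sqrt\ell\bar\beta$. We first count the resonant pairs that are neither diagonal nor antidiagonal. If $\ell$ is not a square, then $t_1=t_2=0$, and there are $\pl\sqrt m$ of them. Otherwise, for a suitable sign, $\xi'=\xi_1\mp\sqrt\ell\xi_2$ is non-zero and has Euclidean length $\pl1$. Given $\xi'$, the element $\xi_2$ lies in the affine plane $\Nr\xi'\pm\sqrt\ell\langle\xi',\xi_2\rangle=0$. Some element of $\cR^0$ with $|\xi|_*\le\tau_3$ is transverse to this plane. Translating by its first $\lfloor1/\tau_3\rfloor$ multiples shows that there are $\pl\tau_3\sqrt m$ choices for $\xi_2$. So there are $\pl\tau_3m$ such pairs.

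For the non-resonant and the antidiagonal pairs, repeat the proof of Proposition \ref{nonspecial} with $\Pi=B$ and $r=3$. This is permitted because $\tau_3\le\rho^2$. Cases I and II are unchanged. In Case III, every $X$ lies in the resonant $4$-space $U$, so only antidiagonal pairs remain.

Let $U'$ be one of the two antidiagonal $4$-spaces. On $U'$, the ball $\|X\|_\phi\le1$ has volume $\asymp1$ in the variable $\beta$. So $\Lambda\cap U'$ cannot contain four independent vectors of length at most $\rho_2$, and hence $\dim(U\cap U')\le3$. Thus there are $\pl\rho^{-3}N_\phi(\rho)$ antidiagonal $X$ with $\|X\|_\phi\pl1$. By Lemma \ref{integrals}, the integral of this quantity is $\pl\rho\le\rho_1^{50}$.
\end{proof}

\subsection{The Main Term}
Admissible pairs in $\QQ^2$ are diagonal. By Proposition \ref{reduce} and Lemma \ref{offdiag}, $S_{\sigma,\gamma}$ therefore equals the contribution of the diagonal pairs, up to $O(K^{-3})$. There are none unless $\ell$ is a square.

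Let $\ell$ be a square, and write $\gamma=(\sqrt\ell/s)\gamma'$ with $\gamma'$ primitive of norm $s^2$. For each $s\mid\sqrt\ell$, there are $s^2\prod_{p\mid s}(1+1/p)$ such classes $\gamma$. The condition $\sqrt\ell\beta\in\hR\gamma$ defines a sublattice of index $s^2$ in $\hR$, which meets $\QQ$ in $s\ZZ$. By (b), the weight $\omega_\sigma$ depends only on the norm, so a diagonal pair has $\omega=|\omega_\sigma(\beta)|^2$. Also by (b),
\[
\sum_{\beta\in\hR/\cR}|\omega_\sigma(\beta)|^2=1,\qquad\mathbb E_\sigma|\omega_\sigma(0)|^2=\prod_{p\mid D}\frac{1+1/p}{p+1}=\frac1D .
\]

The pairs with $\beta\in s\ZZ$ contribute $4\zeta(2)s^{-2}|\omega_\sigma(0)|^2+O(m^{-1/2})$. The other short pairs are negligible by Lemma \ref{offdiag}. For the long pairs, we use a smooth cutoff at $n\asymp m\rho_1^2$ and replace the sum over $\beta$ by an integral. In the coordinates $(w/\sqrt m,v)$, the lattice $\ell\cR$ has a fundamental domain of diameter $\pl\tau_3$. So the error is $\pl\rho_1^{-10}\tau_3$, and removing the cutoffs costs $O(\rho_1^2)$. We obtain
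\[
\frac8{Ds^2}\int_{n>0}\frac{W(n/m)}n\Big(1+\frac{|v|^2}n\Big)^{-m}d^2w\,d^2v=\frac8{Ds^2}\cdot\frac{\pi^2m}{m-1}\int_0^\infty W(x)\,dx=\frac{4\zeta(2)}{Ds^2},
\]
where $n=|w|^2-|v|^2$. Summing over $\gamma$ and averaging over $\sigma$, we get
\[
\cS(\ell)=\frac{8\zeta(2)}DM(\ell)+O(K^{-1}),\qquad M(k^2)=\frac1k\sum_{s\mid k}\prod_{p\mid s}\Big(1+\frac1p\Big),
\]
with $M(\ell)=0$ for non-squares.

Let a subscript $D$ indicate that the Euler factors at $p\mid D$ are omitted. Then $\varpi_f=L_D(1,\ad f)\zeta_D(2)^{-1}\prod_{p\mid D}(1+1/p)^{-1}$ and $d_m=(m-1)\varphi(D)/12$. So \eqref{exact} becomes
\begin{equation}\label{weighted}
\sum_fL_D(1,\ad f)\lambda_f(\ell)y^{2m}|f(z)|^4=2d_m\zeta_D(2)^2M(\ell)+O(m/K)
\end{equation}
for $\ell\le K$ coprime to $D$.

\subsection{Removing the Weight}
We argue in the manner of Kowalski--Michel \cite{KoM}. Write
\[
\frac1{L_D(s,\ad f)}=\prod_{p\nmid D}\Big(1-\frac{\lambda_f(p^2)}{p^s}+\frac{\lambda_f(p^2)}{p^{2s}}-\frac1{p^{3s}}\Big)=\sum_n\frac{b_f(n)}{n^s},
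\]
and put $A_f=\sum_{n\le\sqrt K}b_f(n)n^{-1}\exp(-n/K^{1/4})$. Each non-zero $b_f(n)$ has the form $\pm\lambda_f(\ell)$, where $\ell\le n^2$ and the sign depend only on $n$. Since $M$ is multiplicative and
\[
1-(p^{-1}-p^{-2})M(p^2)-p^{-3}=(1-p^{-2})^2,
\]
equation \eqref{weighted} gives
\[
\sum_fA_fL_D(1,\ad f)y^{2m}|f(z)|^4=2d_m+O(mK^{-1/8}).
\]

Because $D$ is squarefree, the representations $\ad f$ of $\mathbf{GL}_3$ are cuspidal \cite{GJ} and distinct \cite{Ram}. Their analytic conductors are $O(m^2)$. By the zero density estimate of \cite[\S1]{BTZ}, the cuspidal $L$-functions of $\mathbf{GL}_3$ with analytic conductor at most $R$ have altogether $\ll(RT)^{O(\theta)}$ zeros with $\Re s\ge1-\theta$ and $|\Im s|\le T$. Take $T=m$ and a small fixed $\theta>0$.

All but $m^{O(\theta)}$ forms $f$ have no zero in this region. For these, the Borel--Carath\'eodory and three circles theorems give $1/L_D(s,\ad f)\ll m^\eps$ for $\Re s\ge1-\theta/2$ and $|\Im s|\le m/2$. Shifting contours, we get $A_fL_D(1,\ad f)=1+O(m^\eps K^{-\theta/8})$. By \eqref{KSbound}, the total error from these forms is $O(m^{1+\eps}K^{-\theta/8})$.

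For the exceptional forms, $A_fL_D(1,\ad f)\ll m^\eps$. By Corollary \ref{sup}, they contribute $\ll m^{1-4\delta'+O(\theta)+\eps}$, which saves a power if $\theta$ is small. Since $d_m=\dim S_m(\Gamma)+O(1)$, Theorem \ref{asym} follows. \qed

\end{document}
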